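\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathsf m}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Coulomb collisions, Landau damping and complex deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Vlasov--Poisson--Landau equation with Coulomb collisions, we prove that the roots of Landau's dispersion relation in an explicit strip are the collisionless limits of the eigenvalues of the linearized operator. We also prove that, for every collision frequency, solutions that converge to the Maxwellian in a weighted Sobolev space become spatially homogeneous exponentially fast, despite the absence of a spectral gap. Both results are obtained by moving the velocity into the complex domain.
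\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T^3$ be a flat torus, and let $\nu>0$ and $\kappa_0\geq0$. We consider on $\T^3\times\R^3$ the equation
\begin{equation}\label{eq:vpl}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu Q(F,F),\quad E=-\nabla\phi,\quad -\Delta\phi=\kappa_0\Big(\int F\dd v-1\Big),
\end{equation}
where $Q$ is the Landau operator for the Coulomb interaction:
\[
Q(F,G)=\dv_v\big((a*F)\nabla_vG-(\dv a*F)G\big),\qquad a(y)=|y|^{-3}(|y|^2I-y\otimes y).
\]
This is the Vlasov--Poisson--Landau equation if $\kappa_0=1$, and the Landau equation if $\kappa_0=0$. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\m=\sqrt\mu$. Writing $F=\mu+\m g$, we get
\begin{equation}\label{eq:perturbation}
\partial_tg+v\cdot\nabla_xg-E\cdot v\,\m+\nu Lg=\nu\Gamma(g,g)-E\cdot(\nabla_v-\tfrac v2)g,
\end{equation}
with $\Gamma(f,g)=\m^{-1}Q(\m f,\m g)$ and $Lg=-\Gamma(\m,g)-\Gamma(g,\m)$. Consider a Fourier mode in $x$ whose wave vector has length $k>0$, and rotate $v$ so that this vector is $ke_1$. The linearized equation becomes $\partial_tg=B_\nu g$, where
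\[
B_\nu g=-ikv_1g-\nu Lg-(g,\m)\,b,\qquad b=i\kappa kv_1\m,\qquad\kappa=\kappa_0k^{-2}.
\]
Throughout, $(f,g)=\int fg\dd v$ is bilinear and $\n\cdot$ is the $L^2$ norm.

When $\nu=0$, Landau \cite{Lan} found that the electric field is a superposition of damped waves $e^{\lambda t}$, with $\lambda$ a zero of the entire function
\begin{equation}\label{eq:D0}
D_0(\lambda)=1+\kappa k^2\int_0^\infty te^{-k^2t^2/2-\lambda t}\dd t.
\end{equation}
We call these zeros \emph{Landau roots}. They are not eigenvalues of $B_0$. For a one-dimensional Fokker--Planck model of collisions, Ng, Bhattacharjee and Skiff \cite{NBS} discovered that they are limits of true eigenvalues as $\nu\to0$. The first question we address is whether this is so for Coulomb collisions. The difficulty is that fast particles hardly collide: $L$ has no spectral gap, and the spectrum of $B_\nu$ on $L^2(\R^3)$ is the whole half-plane $\{\re\lambda\leq0\}$ (Proposition \ref{prop:spectrum}). For the same reason, the known rates of relaxation for \eqref{eq:vpl} are slower than exponential. The second question is whether spatial inhomogeneities really decay that slowly.

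Our starting point is the method of J\'ez\'equel and Wang \cite{JW} for the Orr--Sommerfeld equation: one deforms the domain into the complex plane so that the limiting operator becomes elliptic, on the side that is compatible with dissipation. Here we replace $v_1$ by $v_1-i\tau$, which turns $ikv_1$ into $ikv_1+k\tau$. In \cite{JW}, the way back to the real domain is given by ODE theory. This is not available to us, and the deformation does change the spectrum of $B_\nu$. We therefore let the deformation depend on time. The contour leaves the real domain, stays at depth $\tau$, and returns. For velocities $|v|\lesssim R$ the round trip costs a factor $\exp(CR^{3/2})$, which is beaten by a Gaussian tail.

\subsection{Main results}

The diffusion matrix of $L$ is $\sigma=a*\mu$. It is an entire function of $v$. Let $\tau_*$ be the supremum of the numbers $\tau_0>0$ for which there is $c>0$ with
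\begin{equation}\label{eq:taustar}
\re\sigma(v-i\tau e_1)\geq c\,\sigma(v)\quad\text{for all }v\in\R^3,\ |\tau|\leq\tau_0.
\end{equation}
We will prove that $\frac35\leq\tau_*\leq\sqrt2$. We also fix $\eta\in(\frac32,2)$ and set $w(v)=\exp(\jv^\eta)$. The domain of $B_\nu$ in $L^2(\R^3)$ is given in \S\ref{sub:evolution}. The multiplicity of an eigenvalue $\lambda$ is the dimension of $\bigcup_n\ker(\lambda-B_\nu)^n$.

\begin{theorem}\label{thm:limit}
Fix $k>0$, and let $\gamma\in(0,\tau_*k)$ be such that no Landau root has real part $-\gamma$. Let $\mathcal R$ be the finite set of Landau roots with real part larger than $-\gamma$. For every small $r>0$ there is $\nu_0>0$ such that, for $\nu\in(0,\nu_0)$:
\begin{enumerate}[label=(\roman*)]
\item every eigenvalue of $B_\nu$ with $\re\lambda\geq-\gamma$ is at distance less than $r$ from $\mathcal R$;
\item if $\lambda_0\in\mathcal R$ is a zero of order $d$ of $D_0$, then $B_\nu$ has exactly $d$ eigenvalues $\lambda_1(\nu),\dots,\lambda_d(\nu)$ in $\{|\lambda-\lambda_0|<r\}$, counted with multiplicity.
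\end{enumerate}
These eigenvalues tend to $\lambda_0$ as $\nu\to0$, and their symmetric polynomials have asymptotic expansions to all orders in integer powers of $\nu$.
\end{theorem}

Although they are embedded in the spectrum, these eigenvalues govern the evolution of all localized data. No regularity is required.

\begin{theorem}\label{thm:expansion}
In the setting of Theorem \ref{thm:limit}, let $\nu\in(0,\nu_0)$. There are $C>0$ and, for each eigenvalue $\lambda$ with $\re\lambda>-\gamma$, a bounded operator $\Pi_\lambda$ from $w^{-1}L^2$ to the corresponding generalized eigenspace, such that
\[
\Big\|e^{tB_\nu}f-\sum_\lambda e^{tB_\nu}\Pi_\lambda f\Big\|\leq Ce^{-\gamma t}\n{wf}\quad\text{for }t\geq0.
\]
\end{theorem}

Our last result concerns the nonlinear equation, with no smallness assumption on $\nu$. Let $\langle g\rangle_x$ be the average of $g$ over $\T^3$, and $k_0$ the smallest length of a non-zero wave vector of $\T^3$.

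\begin{theorem}\label{thm:nonlinear}
For every $\nu>0$ there is $\gamma>0$ with the following property. If $g$ solves \eqref{eq:perturbation}, with $w^2g\in C([0,\infty);H^4(\T^3\times\R^3))$ and
\begin{equation}\label{eq:convergence}
\n{w^2g(t)}_{H^4}\underset{t\to\infty}\longrightarrow0,
\end{equation}
then there is $C>0$ such that
\begin{equation}\label{eq:homogenization}
\n{g(t)-\langle g(t)\rangle_x}_{L^2(\T^3\times\R^3)}+\n{E(t)}_{L^2(\T^3)}\leq Ce^{-\gamma t}\quad\text{for }t\geq0.
\end{equation}
The same bound holds for every solution of the linearized equation with $wg(0)\in L^2$.

Moreover, let $\gamma\in(0,\tau_*k_0)$ be such that the Landau roots of all non-zero wave vectors of $\T^3$ satisfy $\re\lambda<-\gamma$. Then this value of $\gamma$ can be used for all sufficiently small $\nu$.
\end{theorem}

\begin{remark}
For $\kappa_0=0$, Strain and Guo \cite{SG} consider data with the mass, momentum and energy of $\mu$, such that $g(0)$ is small in a Gaussian-weighted $H^8$ norm. They prove that the solution stays bounded in such a norm and tends to $0$ like $\exp(-ct^{2/3})$ once the Gaussian weight is removed. By interpolation, these solutions satisfy \eqref{eq:convergence}. For global solutions with a field, see \cite{Guo12,CLN}. Our proofs do not use these results.
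\end{remark}

\begin{remark}\label{rem:scope}
The strip $\re\lambda>-\tau_*k$ contains the Langmuir wave in the weakly damped regime, see \S\ref{sec:examples}. We do not know whether the Landau roots outside this strip are limits of eigenvalues. The constants $C$ depend on $\nu$, as they must, since $g$ does not decay in $L^2$ when $\nu=0$. We claim no exponential decay for $\langle g\rangle_x$.
\end{remark}

\subsection{Context}

The model used in \cite{NBS} is that of Lenard and Bernstein \cite{LB}. Its diffusion coefficient is constant, and its dispersion function can be written explicitly, see Short and Simon \cite{SS}. For the Coulomb operator, the damping of plasma waves has been computed numerically, for instance in \cite{Jor}. We are not aware of an earlier proof that a Landau root gives rise to an eigenvalue.

The operator $L$ was analysed by Degond and Lemou \cite{DL}, and solutions near $\mu$ were constructed by Guo \cite{Guo02,Guo12}. Stretched exponential relaxation was obtained in \cite{SG}, and in larger spaces in \cite{CM}. In the weakly collisional regime, Tristani \cite{Tri} proved uniform linear Landau damping for model collision operators. For \eqref{eq:vpl}, Chaturvedi, Luk and Nguyen \cite{CLN} proved Landau damping and enhanced dissipation for Sobolev data of size $\nu^{1/3}$. Bedrossian, Zhao and Zi \cite{BZZ} treated Gevrey data of size independent of $\nu$, and proved a collisionless limit for solutions. These works give bounds that are uniform in $\nu$, which we do not attempt. To our knowledge, all earlier decay rates for the $L^2$ norm of $g-\langle g\rangle_x$ are subexponential, even for the linearized equation. Theorem \ref{thm:nonlinear} gives an exponential rate, and Theorem \ref{thm:expansion} gives the exact linear one when $\nu$ is small and $\mathcal R\neq\emptyset$.

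Complex deformation of the velocity was used in the collisionless case by Degond \cite{Deg} and by Crawford and Hislop \cite{CH}, following Aguilar and Combes \cite{AC}. The idea that it makes a small dissipation a harmless perturbation comes from \cite{Zwo,GZ,JW}. Analytic norms whose radius varies in time are familiar from Foias and Temam \cite{FT}, and the splitting at a velocity that grows with time goes back to Caflisch \cite{Caf}.

The exponent $\frac32$ has a simple heuristic explanation. Free streaming creates oscillations of frequency $kt$ in $v$, and the smallest eigenvalue of $\sigma(v)$ is of order $\jv^{-3}$. This suggests a damping factor $\exp(-c\nu k^2t^3\jv^{-3})$, in line with the cubic law of Su and Oberman \cite{SO}. The product of this factor with $w^{-1}$ decays faster than any exponential of $t$, uniformly in $v$, exactly when $\eta>\frac32$.

\subsection{Structure of the paper}

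The deformed collision operator is introduced in \S\ref{sec:deformation}. The time-dependent deformation is carried out in \S\ref{sec:estimates}, where we prove exponential decay in the absence of a field. Theorems \ref{thm:limit} and \ref{thm:expansion} are proved in \S\ref{sec:limit}, and Theorem \ref{thm:nonlinear} in \S\ref{sec:nonlinear}. We end with examples in \S\ref{sec:examples}.

\section{Complex deformation}\label{sec:deformation}

In this section, $s$ is a complex number with $|s|\leq2$, and $z=v+se_1$. Dot and cross products are extended bilinearly to $\C^3$. We study $\sigma(z)$ in \S\ref{sub:sigma}, the deformed collision operator in \S\ref{sub:forms}, and the associated evolution problems in \S\ref{sub:evolution}.

\subsection{The diffusion matrix}\label{sub:sigma}

With $c_0=\sqrt{2/\pi}$, define the entire functions
\[
\alpha(q)=2c_0\int_0^1u^2e^{-u^2q/2}\dd u,\qquad\beta(q)=c_0\int_0^1u^2(1-u^2)e^{-u^2q/2}\dd u.
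\]
The matrix $\sigma$ is the Hessian of the radial function $\Phi=|\cdot|*\mu$, and $\Delta\Phi=2c_0\int_0^1e^{-u^2|v|^2/2}\dd u$. Hence $\nabla\Phi=c_0v\int_0^1(1-u^2)e^{-u^2|v|^2/2}\dd u$. Differentiating once more and integrating by parts in $u$, we find
\begin{equation}\label{eq:sigma}
\sigma(z)\xi\cdot\xi'=\alpha(z\cdot z)\,\xi\cdot\xi'+\beta(z\cdot z)\,(z\times\xi)\cdot(z\times\xi').
\end{equation}
The $j$-th derivatives of $\alpha$ and $\beta$ at $z\cdot z$ are $O(\jv^{-3-2j})$, and $\alpha(|v|^2),\beta(|v|^2)\geq c\jv^{-3}$. Writing $|\xi|_\sigma^2=\sigma(v)\xi\cdot\bar\xi$, we deduce that
\begin{equation}\label{eq:metric}
|\xi|_\sigma^2\asymp\jv^{-3}(|\xi|^2+|v\times\xi|^2),\qquad|\sigma(z)\xi\cdot\xi'|\leq C|\xi|_\sigma|\xi'|_\sigma,
\end{equation}
and that $\sigma(z)\asymp\sigma(v)$ when $s$ is real.

\begin{lemma}\label{lem:elliptic}
We have $\frac35\leq\tau_*\leq\sqrt2$.
\end{lemma}

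\begin{proof}
Let $|\tau|\leq\frac35$ and $z=v-i\tau e_1$. Then $q=z\cdot z=p-2i\tau v_1$ with $p=|v|^2-\tau^2$. Put $I_j=\int_0^1u^{2j}e^{-u^2p/2}\dd u$. The ratio $I_3/I_1$ is the mean of $u^4$ for the density proportional to $u^2e^{-u^2p/2}$. It is at most $1$, it decreases with $p$, and it equals $\frac37$ at $p=0$. Integration by parts gives $pI_{j+1}\leq(2j+1)I_j$, so $I_3/I_1\leq15p^{-2}$ for $p>0$. Distinguishing the cases $p\leq0$, $0\leq p\leq6$ and $p\geq6$, we get
\[
v_1^2I_3/I_1\leq(p+\tau^2)I_3/I_1\leq\tfrac{11}4.
\]
Multiplying the density by the decreasing function $1-u^2$ can only lower the mean of $u^4$. Since $\cos(\tau v_1u^2)\geq1-\frac12\tau^2v_1^2u^4$ and $\frac9{50}\cdot\frac{11}4<\frac12$, it follows that
\[
\re\alpha(q)\geq\tfrac12\alpha(p),\qquad\re\beta(q)\geq\tfrac12\beta(p),\qquad|\beta(q)|\leq\beta(p)\leq\tfrac12\alpha(p).
\]
For $\xi\in\R^3$, set $X=v\times\xi$, $Y=e_1\times\xi$ and $\beta(q)=\beta_1+i\beta_2$. By \eqref{eq:sigma} and Young's inequality,
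\begin{align*}
\re\sigma(z)\xi\cdot\xi&=\re\alpha(q)|\xi|^2+\beta_1(|X|^2-\tau^2|Y|^2)+2\tau\beta_2X\cdot Y\\
&\geq\Big(\re\alpha(q)-\frac54\tau^2\frac{|\beta(q)|^2}{\beta_1}\Big)|\xi|^2+\frac{\beta_1}5|X|^2\geq\frac{\alpha(p)}{20}|\xi|^2+\frac{\beta(p)}{10}|X|^2.
\end{align*}
As $\alpha$ and $\beta$ are decreasing on $\R$, \eqref{eq:taustar} holds with $c=\frac1{20}$.

For the upper bound, take $v=ne_2$ and $\xi=e_2$. Then $\sigma(z)\xi\cdot\xi=\alpha(p)-\tau^2\beta(p)$, and $\alpha(p)/\beta(p)\to2$ as $n\to\infty$.
\end{proof}

\subsection{The deformed collision operator}\label{sub:forms}

The bilinear form of $L$ is the value at $s=0$ of
\[
\ell_s(g,h)=\int\sigma(z)(\nabla+\tfrac z2)g\cdot(\nabla+\tfrac z2)h\dd v-\int(a*j_sg)\cdot j_sh\dd v,
\]
where $j_sg=\m(z)(\nabla+\frac z2)g$. We denote by $L_s$ the corresponding operator. For real $s$, it is the conjugate of $L$ by the translation $g\mapsto g(\cdot+se_1)$. The singular kernel $a$ is not deformed, because it only sees differences of velocities. We will use the classical facts \cite{DL,Guo02} that $\ell_0(g,\bar g)\geq0$, with equality exactly on the span of $\m$, $v_j\m$ and $|v|^2\m$.

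Since $\sigma(z)z=\alpha(z\cdot z)z$, an integration by parts gives
\begin{equation}\label{eq:form}
\ell_s(g,h)=\int\big(\sigma(z)\nabla g\cdot\nabla h+W(z)gh\big)\dd v-\int(a*j_sg)\cdot j_sh\dd v,
\end{equation}
with $W=\frac14\sigma z\cdot z-\frac12\dv(\sigma z)=O(\jv^{-1})$. Moreover $j_sg=\nabla(\m(z)g)+z\m(z)g$, and the norms of $\m(z)g$ and $z\m(z)g$ in $L^1\cap L^2$ are at most $C\n{e^{-|v|^2/8}g}$. As $|\hat a(\xi)|\leq C|\xi|^{-2}$, which is locally integrable, Plancherel's formula yields
\begin{equation}\label{eq:nonlocal}
\Big|\int(a*j_sg)\cdot j_sh\dd v\Big|\leq C\n{e^{-|v|^2/8}g}\n{e^{-|v|^2/8}h}.
\end{equation}

We will need a uniformly elliptic approximation of $L$ that can still be deformed. For $R\geq1$, let $\chi_R=\mathbf 1_{\{|v|>2R\}}*\mu$, which is entire. With a constant $\delta>0$ to be chosen, set
\[
\ell^R_s(g,h)=\ell_s(g,h)+\delta R^{-3}\int\chi_R(z)\nabla g\cdot\nabla h\dd v,
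\]
and $\n g_R^2=\int(|g|^2+|\nabla g|_\sigma^2+R^{-3}|\nabla g|^2)\dd v$. We allow $R=\infty$, in which case the terms with $R^{-3}$ are absent. Let $V_R$ be the space defined by this norm, and $V=V_\infty$. Test functions are dense in $V_R$, and $V_R=H^1$ for finite $R$.

\begin{lemma}\label{lem:forms}
Let $\tau_0<\tau_*$. There are $\delta,R_0,c,C,C_0>0$ such that, for all $R\in[R_0,\infty]$ and $g,h\in V_R$:
\begin{enumerate}[label=(\roman*)]
\item $\ell_s^R(g,h)$ is holomorphic in $|s|<2$, and bounded by $C\n g_R\n h_R$;
\item $\re\ell_s^R(g,\bar g)\geq c\n g_R^2-C\n g^2$ for $|s|\leq\tau_0$;
\item $\re\ell_{-i\tau}^R(g,\bar g)\geq-C_0\tau^2\n g^2$ for $0\leq\tau\leq\tau_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\mu(z)|\leq e^2\mu(\re z)$. Hence $|\chi_R(z)|\leq e^2$ everywhere, and $|1-\chi_R(z)|\leq\frac12$ for $|v|\geq3R$ if $R_0$ is large. The first point follows from \eqref{eq:metric}, \eqref{eq:form} and \eqref{eq:nonlocal}.

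For $|s|\leq\tau_0$ we have $\re\sigma(z)\geq c\sigma(v)$, and $\sigma(v)\geq cR^{-3}I$ when $|v|\leq3R$. If $\delta$ is small, we therefore have, for all $v$,
\[
\re\big(\sigma(z)+\delta R^{-3}\chi_R(z)I\big)\geq c'\big(\sigma(v)+R^{-3}I\big).
\]
The matrix on the left is complex symmetric, so this gives (ii).

The function $f(s)=\ell_s^R(g,\bar g)$ is real for real $s$, and $f(0)\geq0$. Thus $2\re f(-i\tau)=f(i\tau)+f(-i\tau)$, and the term of order one in $\tau$ cancels. By (i), Cauchy's estimates and (ii), we get for $\tau\leq1$
\[
\re f(-i\tau)\geq f(0)-C\tau^2\n g_R^2\geq f(0)-C'\tau^2\big(f(0)+\n g^2\big).
\]
This proves (iii) for small $\tau$. For the remaining values, (iii) follows from (ii).
\end{proof}

\subsection{Evolution problems}\label{sub:evolution}

Let $A(t)$ be a measurable family of uniformly bounded bilinear forms on $V_R$, with $\re A(t)(g,\bar g)\geq c\n g_R^2-C\n g^2$. A solution of
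\begin{equation}\label{eq:lions}
\partial_tg+ikv_1g+A(t)g=S
\end{equation}
on $[0,T]$ is a distributional solution with $g\in L^2(0,T;V_R)$ and $\partial_t(e^{ikv_1t}g)\in L^2(0,T;V_R')$. Multiplication by $e^{ikv_1t}$ is an isomorphism of $V_R$, locally uniformly in $t$, and removes the term $ikv_1$. So Lions' theorem \cite[Chapter 3]{LM} applies. For $g(0)\in L^2$ and $S\in L^2(0,T;V_R')$, there is a unique solution, it is continuous with values in $L^2$, and
\begin{equation}\label{eq:energy}
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\n{\omega g}^2+\re A(t)(g,\omega^2\bar g)=\re(S,\omega^2\bar g)
\end{equation}
for every real, bounded and Lipschitz function $\omega(v)$. Note that $k$ does not appear in \eqref{eq:energy}. If $A$ depends holomorphically on a parameter, then so does the solution, as it is given by the inverse of a holomorphic family of isomorphisms.

Taking $A=iks+\nu\ell_s$ with $|s|<\tau_0$, we obtain a semigroup $G_s(t)=e^{-tM_s}$ on $L^2$. Here $M_s=ikz_1+\nu L_s$, with domain $\{g\in V:M_sg\in L^2\}$. Indeed, such a $g$ is a constant solution of \eqref{eq:lions} with $S=M_sg$, and the resolvent of the generator takes its values in $V$. We drop the index when $s=0$, and give $B_\nu$ the domain of $M$. By Lemma \ref{lem:forms},
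\begin{equation}\label{eq:deformed}
\n{G_{-i\tau}(t)}_{L^2\to L^2}\leq e^{-\gamma_\tau t},\qquad\gamma_\tau:=k\tau-C_0\nu\tau^2,\qquad0<\tau<\tau_0.
\end{equation}
Observe that, whatever the value of $\nu$, we have $\gamma_\tau>0$ for small $\tau$. Finally, since $\ell_0$ is symmetric, $(G(t')f,G(t-t')h)$ does not depend on $t'$, and so
\begin{equation}\label{eq:symmetry}
(G(t)f,h)=(f,G(t)h).
\end{equation}

\section{Technical estimates}\label{sec:estimates}

Our aim in this section is to transfer \eqref{eq:deformed} to the real domain. In view of the nonlinear problem, we allow small perturbations of $L$.

\begin{definition}\label{def:perturbation}
A \emph{perturbation of size $\varepsilon$} is a family of forms
\[
P_s(t)(g,h)=\int\mathbf P(t,z)(g,\nabla g)\cdot(h,\nabla h)\dd v,
\]
where the $4\times4$ matrix $\mathbf P(t,z)$ is continuous in $t\geq0$ and entire in $z$, and the integrand is bounded by $\varepsilon(|g|+|\nabla g|_\sigma)(|h|+|\nabla h|_\sigma)$ for $|s|\leq2$.
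\end{definition}

Let $G_P(t,t')$ be the propagator of \eqref{eq:lions} for $A=\nu(\ell_0+P_0(t))$, and $G_P^R(t,t')$ the propagator for $A=\nu(\ell_0^R+P_0(t))$. We fix $\nu>0$, $0<\tau<\tau_0<\tau_*$ and $0<\gamma<\gamma_1$, and we assume that $k$ satisfies $\gamma_\tau\geq\gamma_1$. In this section, constants may depend on these fixed parameters and on $\eta$, but not on $k$, $R$ or $P$.

\begin{proposition}\label{prop:decay}
There are $\varepsilon_0,C>0$ such that, for every perturbation of size at most $\varepsilon_0$,
\[
\n{G_P(t,t')f}\leq Ce^{-\gamma(t-t')}\n{wf}\quad\text{for }t\geq t'\geq0.
\]
\end{proposition}

\subsection{Moving the contour}

The main step is the following estimate for the regularized equation.

\begin{lemma}\label{lem:moving}
Let $\gamma_2\in(0,\gamma_1)$. There are $\varepsilon_0,C>0$ such that, if $P$ has size at most $\varepsilon_0$, $R\in[R_0,\infty)$ and $T\geq2R^{3/2}$, then
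\[
\n{G_P^R(T,0)}_{L^2\to L^2}\leq\exp\big(-\gamma_2T+CR^{3/2}\big).
\]
\end{lemma}

\begin{proof}
Let $\theta(t)=\min(1,R^{-3/2}t,R^{-3/2}(T-t))$. For $f\in L^2$ and $\zeta\in\C$ with $|\zeta|<\tau_0$, let $h_\zeta$ solve
\[
\partial_th+ik(v_1+\zeta\theta(t))h-\zeta\theta'(t)\partial_{v_1}h+\nu\big(\ell^R_{\zeta\theta(t)}+P_{\zeta\theta(t)}(t)\big)h=0,\qquad h(0)=f.
\]
This problem is of the form \eqref{eq:lions} on $V_R=H^1$, so $h_\zeta(T)$ is holomorphic in $\zeta$. When $\zeta$ is real, $h_\zeta(t)$ is the translate of $G_P^R(t,0)f$ by $\zeta\theta(t)e_1$. Since $\theta(T)=0$, we have $h_\zeta(T)=G_P^R(T,0)f$ for real $\zeta$, and therefore for all $\zeta$.

We take $\zeta=-i\tau$ and use \eqref{eq:energy} with $\omega=1$. Let $\varepsilon$ be the size of $P$. Where $\theta=1$, points (ii) and (iii) of Lemma \ref{lem:forms} give
\[
\re(\ell^R_{-i\tau}+P_{-i\tau})(h,\bar h)\geq(1-C\varepsilon)\re\ell^R_{-i\tau}(h,\bar h)-C\varepsilon\n h^2\geq-(C_0\tau^2+C\varepsilon)\n h^2.
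\]
Hence $\frac12\frac{\mathrm d}{\mathrm dt}\n h^2\leq-\gamma_2\n h^2$ there, if $\varepsilon_0$ is small. On the two remaining intervals, we discard the term $-k\tau\theta\n h^2\leq0$ and use point (ii):
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\n h^2\leq\tau R^{-3/2}\n{\nabla h}\n h-\tfrac12c\nu R^{-3}\n{\nabla h}^2+C\nu\n h^2\leq C'\n h^2.
\]
These intervals have total length $2R^{3/2}$, and the result follows.
\end{proof}

\subsection{Removing the regularization}

We first record a weighted energy estimate. We write $\n{wS}_{V'}$ for the best constant in $|(S,h)|\leq C\n{h/w}_V$.

\begin{lemma}\label{lem:weighted}
Let $P$ be a perturbation of small size, and let $g$ solve \eqref{eq:lions} with $A=\nu(\ell_0+P_0)$. For $\omega=1$ or $\omega=w$, and $t\geq t'$,
\[
\n{\omega g(t)}^2+\int_{t'}^t\n{\omega g}_V^2\leq Ce^{C(t-t')}\Big(\n{\omega g(t')}^2+\int_{t'}^t\n{\omega S}_{V'}^2\Big).
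\]
\end{lemma}

\begin{proof}
Use \eqref{eq:energy} with $\omega_n=\min(\omega,n)$. As $w$ is radial, \eqref{eq:metric} gives $|\nabla\omega_n|_\sigma\leq C\jv^{\eta-5/2}\omega_n\leq C\omega_n$. Together with \eqref{eq:form}, \eqref{eq:nonlocal} and Definition \ref{def:perturbation}, this shows that
\[
\re(\ell_0+P_0)(g,\omega_n^2\bar g)\geq c\n{\omega_ng}_V^2-C\n{\omega_ng}^2.
\]
Multiplication by $\omega_n/\omega$ is bounded on $V$ uniformly in $n$, so $|(S,\omega_n^2\bar g)|\leq C\n{\omega S}_{V'}\n{\omega_ng}_V$. We apply Gronwall's lemma and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
We may assume that $t'=0$. Let $g(t)=G_P(t,0)f$ and $d(t)=g(t)-G_P^R(t,0)f$. Since $\jv^3\leq Cw$, Lemma \ref{lem:weighted} shows that $g\in L^2(0,T;H^1)$. Thus $d$ solves the regularized equation with $d(0)=0$ and source $-\nu\delta R^{-3}\dv(\chi_R\nabla g)$. On the real domain $\chi_R\geq0$, so \eqref{eq:energy} and the Cauchy--Schwarz inequality give
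\[
\tfrac{\mathrm d}{\mathrm dt}\n d^2\leq C\n d^2+C\int\chi_R|\nabla g|^2\dd v.
\]
We have $\chi_R\leq Ce^{-R^2/4}$ for $|v|\leq R$, and $\chi_R\leq1$ elsewhere. Hence $\chi_R\leq Ce^{-R^\eta}w$, and the last integral is at most $Ce^{-R^\eta}\n{wg}_V^2$. By Lemma \ref{lem:weighted}, we obtain
\[
\n{d(T)}\leq Ce^{C_1T-R^\eta/2}\n{wf}.
\]
Choose $R$ such that $R^\eta=2(C_1+\gamma)T$. Since $\eta>\frac32$, we have $R^{3/2}=o(T)$ as $T\to\infty$. Lemma \ref{lem:moving} with $\gamma_2\in(\gamma,\gamma_1)$ then gives the estimate for large $T$. For bounded $T$, it follows from Lemma \ref{lem:weighted}.
\end{proof}

For $T\in\mathbb N$, let us introduce the norms
\[
\n g_X^2=\sup_{t\leq T}e^{2\gamma t}\n{g(t)}^2+\int_0^Te^{2\gamma t}\n g_V^2\dd t,\qquad\n S_Y^2=\int_0^Te^{2\gamma t}\n{wS}_{V'}^2\dd t.
\]

\begin{lemma}\label{lem:source}
If $P$ has small enough size, the solutions of \eqref{eq:lions} with $A=\nu(\ell_0+P_0)$ satisfy $\n g_X\leq C(\n{wg(0)}+\n S_Y)$, with $C$ independent of $T$.
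\end{lemma}

\begin{proof}
Let $\gamma'\in(\gamma,\gamma_1)$, and let $g_j$ be the solution with zero data and source $\mathbf 1_{[j,j+1]}S$. We use Lemma \ref{lem:weighted} with $\omega=w$ on $[j,j+1]$, Proposition \ref{prop:decay} with rate $\gamma'$ after time $j+1$, and Lemma \ref{lem:weighted} with $\omega=1$ on $[n,n+1]$. For $n\geq j$, this gives
\[
\sup_{[n,n+1]}\n{g_j}+\n{g_j}_{L^2(n,n+1;V)}\leq Ce^{-\gamma'(n-j)}\n{wS}_{L^2(j,j+1;V')}.
\]
We sum over $j$ by Young's convolution inequality. The contribution of $g(0)$ is estimated in the same way.
\end{proof}

\section{Landau roots as collisionless limits}\label{sec:limit}

We now put the field back. In \S\ref{sub:dispersion} we identify the eigenvalues of $B_\nu$ with the zeros of a scalar function. In \S\ref{sub:proofs} we expand this function on the deformed domain, and prove Theorems \ref{thm:limit} and \ref{thm:expansion}. The first correction to a simple root is computed in \S\ref{sub:first}, and the spectrum of $B_\nu$ in \S\ref{sub:spectrum}.

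\subsection{The dispersion function}\label{sub:dispersion}

Let $\tau\in(0,\tau_0)$ be such that $\gamma_\tau>0$. For $\re\lambda>-\gamma_\tau$ and $wf\in L^2$, Proposition \ref{prop:decay} with $P=0$ allows us to define
\[
\mathcal G(\lambda)f=\int_0^\infty e^{-\lambda t}G(t)f\dd t\in L^2.
\]
This is a holomorphic function of $\lambda$, and $(\lambda+M)\mathcal G(\lambda)f=f$ because $M$ is closed. We set
\[
K_\nu(t)=(G(t)b,\m),\qquad D_\nu(\lambda)=1+(\mathcal G(\lambda)b,\m)=1+\int_0^\infty e^{-\lambda t}K_\nu(t)\dd t.
\]
Write $b_s=b(z)$ and $\m_s=\m(z)$. The function $s\mapsto(G_s(t)b_s,\m_s)$ is holomorphic for $|s|<\tau_0$ and constant for real $s$. It is therefore constant, and \eqref{eq:deformed} gives, with $s=-i\tau$,
\begin{equation}\label{eq:kernel}
|K_\nu(t)|\leq C\kappa ke^{-\gamma_\tau t},\qquad D_\nu(\lambda)=1+\big((\lambda+M_s)^{-1}b_s,\m_s\big).
\end{equation}
Here $C$ does not depend on $k$ or $\nu$. By the Riemann--Lebesgue lemma, $D_\nu(\lambda)\to1$ as $|\lambda|\to\infty$ in $\{\re\lambda\geq-\gamma\}$, for every $\gamma<\gamma_\tau$.

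\begin{proposition}\label{prop:eigenvalues}
Let $\re\lambda_0>-\gamma_\tau$. The multiplicity of $\lambda_0$ as an eigenvalue of $B_\nu$ is the order of vanishing of $D_\nu$ at $\lambda_0$. Moreover, $D_\nu$ has no zero with $\re\lambda\geq0$.
\end{proposition}

\begin{proof}
Let us check first that $\lambda_0+M$ is injective. If $(\lambda_0+M)g=0$ and $f\in C_c^\infty$, then $e^{\lambda_0t}(g,f)=(g,G(t)f)$ by \eqref{eq:symmetry}. By Proposition \ref{prop:decay}, the right-hand side decays faster than $e^{t\re\lambda_0}$. Thus $g=0$.

Let $u_j$ and $d_j$ be the Taylor coefficients at $\lambda_0$ of $\mathcal G(\lambda)b$ and $D_\nu(\lambda)$, and let $u_{-1}=0$. We have $(\lambda_0+M)u_0=b$ and $(\lambda_0+M)u_j=-u_{j-1}$ for $j\geq1$. Expanding the identity $(\lambda-B_\nu)\mathcal G(\lambda)b=D_\nu(\lambda)b$, we also get
\begin{equation}\label{eq:chain}
(\lambda_0-B_\nu)u_j=-u_{j-1}+d_jb.
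\end{equation}
By injectivity, an element $g$ of $\ker(\lambda_0-B_\nu)$ equals $-(g,\m)u_0$. So this kernel has dimension at most one, and it is trivial if $D_\nu(\lambda_0)\neq0$. If $D_\nu$ vanishes to order $d\geq1$, then $b\neq0$, and $u_0,\dots,u_{d-1}$ is a Jordan chain by \eqref{eq:chain}. If the multiplicity were larger than $d$, there would be $g$ with $(\lambda_0-B_\nu)g=-u_{d-1}$. Injectivity of $\lambda_0+M$ would give $g=u_d-(g,\m)u_0$, and \eqref{eq:chain} would give $d_db=0$, a contradiction.

For $g$ in the domain of $B_\nu$, put $\rho=(g,\m)$ and $h=g+\kappa\rho\m$. Then $B_\nu g=-Mh$, so that
\begin{equation}\label{eq:dissipative}
\re(B_\nu g,\bar h)=-\nu\ell_0(h,\bar h),\qquad(g,\bar h)=\n g^2+\kappa|\rho|^2.
\end{equation}
Suppose that $B_\nu g=\lambda g$ with $\re\lambda\geq0$. Then $\ell_0(h,\bar h)=0$, so $Lg=0$ and $g=\pi(v)\m$ for a polynomial $\pi$. The equation becomes $(\lambda+ikv_1)\pi=-i\kappa k\rho v_1$. Hence $\pi$ is the constant $\rho$, and $(1+\kappa)\rho=0$. Thus $g=0$.
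\end{proof}

\subsection{Perturbation theory}\label{sub:proofs}

Given $\gamma<\tau_*k$, we choose $\gamma/k<\tau<\tau_0<\tau_*$ and set $s=-i\tau$. For small $\nu$, the difference $\gamma_\tau-\gamma$ is bounded below by a positive constant.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
For $\re\lambda\geq-\gamma$, let $H_\lambda$ be the multiplication by $(\lambda+ikz_1)^{-1}$. Since $\re(\lambda+ikz_1)\geq k\tau-\gamma$, it is continuous on the Schwartz space, uniformly in $\lambda$. The operator $L_s$ is also continuous on this space: its differential part has coefficients with bounded derivatives, and its nonlocal part has Gaussian factors on both sides of the convolution by $a$. Iterating the resolvent identity, we get for every $N$
\[
(\lambda+M_s)^{-1}b_s=\sum_{j<N}(-\nu)^jH_\lambda(L_sH_\lambda)^jb_s+(-\nu)^N(\lambda+M_s)^{-1}(L_sH_\lambda)^Nb_s.
\]
By \eqref{eq:deformed}, $(\lambda+M_s)^{-1}$ is bounded on $L^2$ uniformly in $\lambda$ and small $\nu$. Hence \eqref{eq:kernel} gives, uniformly for $\re\lambda\geq-\gamma$,
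\begin{equation}\label{eq:Dexpansion}
D_\nu(\lambda)=1+\sum_{j<N}(-\nu)^j\big(H_\lambda(L_sH_\lambda)^jb_s,\m_s\big)+O(\nu^N).
\end{equation}
A contour shift shows that $(e^{-ikz_1t}b_s,\m_s)=\kappa k^2te^{-k^2t^2/2}$. So the leading term in \eqref{eq:Dexpansion} is $D_0(\lambda)$.

The function $D_0$ tends to $1$ at infinity in $\{\re\lambda\geq-\gamma\}$. Thus $\mathcal R$ is finite, and $|D_0|$ is bounded below in this half-plane outside the discs of radius $r$ centred on $\mathcal R$. Points (i) and (ii) now follow from Rouch\'e's theorem and Proposition \ref{prop:eigenvalues}. As $r$ is arbitrary, the eigenvalues converge. Finally, the power sums
\[
\sum_{j=1}^d\lambda_j(\nu)^n=\frac1{2\pi i}\oint_{|\lambda-\lambda_0|=r}\lambda^n\frac{D_\nu'(\lambda)}{D_\nu(\lambda)}\dd\lambda
\]
have asymptotic expansions by \eqref{eq:Dexpansion}, and they generate the symmetric polynomials.
\end{proof}

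\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Consider the meromorphic function
\[
Z(\lambda)=\frac{(\mathcal G(\lambda)f,\m)}{D_\nu(\lambda)}\,\mathcal G(\lambda)b,\qquad\re\lambda>-\gamma_\tau.
\]
One checks that $(\lambda-B_\nu)(\mathcal G(\lambda)f-Z(\lambda))=f$. Therefore $Z$ is the Laplace transform of $G(t)f-e^{tB_\nu}f$ for large $\re\lambda$. By Proposition \ref{prop:decay} and Plancherel's formula, $\mathcal G(\lambda)f$ and $\mathcal G(\lambda)b$ are square integrable on each vertical line in $\{\re\lambda\geq-\gamma\}$. They also tend to zero at infinity in this half-plane. Since $|D_\nu|$ is bounded below on $\{\re\lambda=-\gamma\}$, we can move the inversion contour to this line:
\[
e^{tB_\nu}f=G(t)f-\sum\operatorname{Res}\big(e^{\lambda t}Z(\lambda)\big)-\frac1{2\pi i}\int_{\re\lambda=-\gamma}e^{\lambda t}Z(\lambda)\dd\lambda.
\]
The first and last terms are $O(e^{-\gamma t}\n{wf})$. At a pole $\lambda_0$, let $y_n$ be the coefficient of $(\lambda-\lambda_0)^{-n}$ in $-Z$. Then $(B_\nu-\lambda_0)y_n=y_{n+1}$ for $n\geq1$. So $\Pi_{\lambda_0}f:=y_1$ is a generalized eigenvector, and the residue of $-e^{\lambda t}Z(\lambda)$ at $\lambda_0$ is $e^{tB_\nu}y_1$.
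\end{proof}

By \eqref{eq:symmetry}, $(\mathcal G(\lambda)f,\m)=(f,\mathcal G(\lambda)\m)$, and $\mathcal G(\lambda)\m\neq0$. Hence each eigenvalue in Theorem \ref{thm:expansion} is a pole of $Z$ for some $f$, and does appear in the expansion.

\subsection{First order perturbation of a simple root}\label{sub:first}

\begin{proposition}
Let $\lambda_0\in\mathcal R$ be simple, and let $\varphi=\m_s/(\lambda_0+ikz_1)$ with $s=-i\tau$ as above. Then the eigenvalue near $\lambda_0$ satisfies
\[
\lambda(\nu)=\lambda_0+\nu\lambda_0\frac{\ell_s(\varphi,\varphi)}{(ikz_1\varphi,\varphi)}+O(\nu^2).
\]
\end{proposition}

\begin{proof}
We have $H_{\lambda_0}b_s=\kappa(\m_s-\lambda_0\varphi)$ and $L_s\m_s=0$. So the coefficient of $\nu$ in \eqref{eq:Dexpansion} at $\lambda_0$ is $\kappa\lambda_0\ell_s(\varphi,\varphi)$. On the other hand, $D_0'(\lambda_0)=-\kappa(ikz_1\varphi,\varphi)$, which is not zero.
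\end{proof}

\subsection{The spectrum on the real domain}\label{sub:spectrum}

The next result shows that the eigenvalues above are not isolated in the spectrum, and that exponential decay fails without a weight.

\begin{proposition}\label{prop:spectrum}
For $\nu>0$, the spectrum of $B_\nu$ on $L^2(\R^3)$ is $\{\re\lambda\leq0\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:dissipative}, the semigroup $e^{tB_\nu}$ is bounded, which gives one inclusion. Conversely, let $\re\lambda\leq0$ and $\psi\in C_c^\infty(\R^3)$. By \eqref{eq:sigma}, $\sigma_{33}(ne_2)\asymp n^{-1}$. Choose $\xi_n=O(n^{1/2})$ with $\nu\xi_n^2\sigma_{33}(ne_2)=-\re\lambda$, and let $g_n=e^{i\xi_nv_3}\psi(v-ne_2)$. On the support of $g_n$, we have $\sigma,W=O(n^{-1})$ and $\nabla\sigma=O(n^{-2})$. The nonlocal terms tend to zero by \eqref{eq:nonlocal}. Hence $\n{(\lambda-B_\nu)g_n}\to\n{(\im\lambda+kv_1)\psi}$. This limit can be made arbitrarily small with $\n\psi=1$.
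\end{proof}

\section{The nonlinear equation}\label{sec:nonlinear}

This section contains the proof of Theorem \ref{thm:nonlinear}. The equation for $g-\langle g\rangle_x$ contains a term that cannot be handled as a source, namely the diffusion created by $\langle g\rangle_x$. It acts at all velocities, while Proposition \ref{prop:decay} loses a weight. Nor can it be deformed, since $\langle g\rangle_x$ is not analytic. In \S\ref{sub:splitting} we split it into an entire part and a part with Gaussian decay. We conclude in \S\ref{sub:conclusion}.

\subsection{Splitting the Coulomb kernel}\label{sub:splitting}

Write $a=a_1+a_2$ with
\[
a_1(y)=\tfrac12\alpha(y\cdot y)\big((y\cdot y)I-y\otimes y\big).
\]
Let $\Gamma=\Gamma_1+\Gamma_2$ be the corresponding decomposition, that is,
\begin{equation}\label{eq:Gammaj}
(\Gamma_j(f,g),h)=-\int\Big[(a_j*\m f)(\nabla-\tfrac v2)g-(\dv a_j*\m f)g\Big]\cdot(\nabla+\tfrac v2)h\dd v.
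\end{equation}

\begin{lemma}\label{lem:splitting}
For functions of $v$, the following holds:
\begin{enumerate}[label=(\roman*)]
\item if $t\mapsto f(t)$ is continuous in $L^2$, then $-\Gamma_1(f(t),\cdot)$ defines a perturbation of size $C\sup_t\n{f(t)}$;
\item $\n{w\Gamma_2(f,g)}_{V'}\leq C\n f_{L^\infty}\n g_V$;
\item $\n{w\Gamma(f,g)}\leq C\n f\n{w^2g}_{H^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients in \eqref{eq:Gammaj} for $j=1$ are entire, because $a_1$ is. For $v_*\in\R^3$ and $y=z-v_*$, we have
\[
|\alpha(y\cdot y)|\leq C\langle v_*\rangle^3\jv^{-3},\qquad|y\times\xi|\leq|v\times\xi|+C\langle v_*\rangle|\xi|,
\]
and $\dv a_1(y)=-\alpha(y\cdot y)y$. Integrating against $\m f(v_*)$ and using \eqref{eq:metric}, we get
\[
|(a_1*\m f)(z)\xi\cdot\xi'|\leq C\n f|\xi|_\sigma|\xi'|_\sigma,\qquad|(\dv a_1*\m f)(z)\cdot\xi|\leq C\n f|\xi|_\sigma.
\]
Since $|z|_\sigma\leq C$, this proves (i).

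Next, we have
\[
|y|^{-3}-\tfrac12\alpha(|y|^2)=c_0\int_1^\infty u^2e^{-u^2|y|^2/2}\dd u\leq C|y|^{-3}e^{-|y|^2/4}.
\]
Hence $|a_2|+|\dv a_2|\leq C(|y|^{-1}+|y|^{-2})e^{-|y|^2/4}$. So the two convolutions in \eqref{eq:Gammaj} for $j=2$ are bounded by $C\n f_{L^\infty}e^{-|v|^2/16}$. This factor absorbs $w$ and all powers of $\jv$, which gives (ii).

Finally, $\dv\dv a=-8\pi\delta_0$, so that
\[
\Gamma(f,g)=(a*\m f):(\nabla-\tfrac v2)^{\otimes2}g+8\pi\m fg.
\]
Point (iii) follows from $\n{a*\m f}_{L^\infty}\leq C\n f$ and $H^2(\R^3)\subset L^\infty$.
\end{proof}

\subsection{Exponential homogenization}\label{sub:conclusion}

We start with the linear estimate that includes the field. Here $k$ ranges over the lengths of the non-zero wave vectors of $\T^3$, and $\kappa=\kappa_0k^{-2}$.

\begin{lemma}\label{lem:field}
Let $\nu>0$, $\tau\in(0,\tau_0)$ and $0<\gamma<k_0\tau-C_0\nu\tau^2$. Assume that, for each $k$, the function $D_\nu$ has no zero with $\re\lambda\geq-\gamma$. If $P$ is a perturbation of small enough size, then the solutions of
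\begin{equation}\label{eq:mode}
\partial_tu+ikv_1u+\nu(\ell_0+P_0(t))u+(u,\m)b=S
\end{equation}
satisfy $\n u_X\leq C(\n{wu(0)}+\n S_Y)$. The constant and the allowed size do not depend on $k$ or $T$.
\end{lemma}

\begin{proof}
By \eqref{eq:kernel}, for $\re\lambda\geq-\gamma$ we have
\begin{equation}\label{eq:largek}
|D_\nu(\lambda)-1|\leq\frac{C\kappa_0}{k(\gamma_\tau-\gamma)},
\end{equation}
which tends to zero as $k\to\infty$. So $|D_\nu|$ is bounded below in this half-plane, uniformly in $k$. By the Paley--Wiener theorem, $\rho\mapsto\rho+K_\nu*\rho$ has a bounded causal inverse on $L^2(\R_+,e^{2\gamma t}\mathrm dt)$. It is thus invertible on $L^2((0,T),e^{2\gamma t}\mathrm dt)$, uniformly in $k$ and $T$.

Let $u^0$ solve \eqref{eq:mode} without the term $(u,\m)b$, with the same data and source. Then $\rho=(u,\m)$ satisfies
\[
\rho(t)+\int_0^tK(t,t')\rho(t')\dd t'=(u^0(t),\m),\qquad K(t,t')=(G_P(t,t')b,\m).
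\]
Note that $\n{wb}$ is bounded uniformly in $k$. Let $\varepsilon$ be the size of $P$, and fix $\gamma'\in(\gamma,k_0\tau-C_0\nu\tau^2)$. We claim that
\[
|K(t,t')-K_\nu(t-t')|\leq C\min\big(e^{-\gamma'(t-t')},\varepsilon e^{C(t-t')}\big).
\]
The first bound is Proposition \ref{prop:decay}. The second follows from Lemma \ref{lem:weighted} with $\omega=1$, applied to $G_P(t,t')b-G(t-t')b$, whose source is $-\nu P_0(t)G(t-t')b$. By Young's inequality and dominated convergence, the two integral operators differ by $o(1)$ in norm as $\varepsilon\to0$. For small $\varepsilon$ we deduce that $\n{e^{\gamma t}\rho}_{L^2(0,T)}\leq C\n{u^0}_X$. It remains to apply Lemma \ref{lem:source} to $u^0$, and then to $u$ with the source $S-\rho b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlinear}]
We first check the assumptions of Lemma \ref{lem:field}. Given $\nu>0$, take $\tau$ small enough that $k_0\tau-C_0\nu\tau^2>0$. By \eqref{eq:largek}, only finitely many values of $k$ need to be considered. For each of them, $D_\nu$ tends to $1$ at infinity and has no zero with $\re\lambda\geq0$, by Proposition \ref{prop:eigenvalues}. So the assumptions hold for small $\gamma>0$. If instead $\gamma$ is as in the last part of the theorem, take $\gamma/k_0<\tau<\tau_0<\tau_*$. Then \eqref{eq:largek} handles large $k$ uniformly in small $\nu$, and \eqref{eq:Dexpansion} handles the other values.

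For the linearized equation, we apply Lemma \ref{lem:field} with $P=0$ and $S=0$ to each Fourier mode and sum the squares.

Now let $g$ be as in the theorem, and $u=g-\langle g\rangle_x$. After a translation in time, we may assume that $\n{w^2g(t)}_{H^4}\leq\varepsilon$ for all $t\geq0$, with $\varepsilon$ as small as we wish. The field depends only on $u$, and $\n E_{L^2}\leq C\n u_{L^2}$. We decompose
\[
\Gamma(g,g)=\Gamma(\langle g\rangle_x,\langle g\rangle_x)+\Gamma(\langle g\rangle_x,u)+\Gamma(u,g),
\]
where the first term does not depend on $x$. Let $u_{\mathbf k}$ be the Fourier coefficient of $u$ with wave vector $\mathbf k\neq0$. After a rotation in $v$, which preserves all our norms, it solves \eqref{eq:mode} with $P_0(t)=-\Gamma_1(\langle g(t)\rangle_x,\cdot)$ and
\[
S_{\mathbf k}=\nu\Gamma_2(\langle g\rangle_x,u_{\mathbf k})+\big[\nu\Gamma(u,g)-E\cdot(\nabla_v-\tfrac v2)g\big]_{\mathbf k}.
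\]
By Lemma \ref{lem:splitting}(i), $P$ has size $C\varepsilon$. By Lemma \ref{lem:splitting}(iii) and the embedding $H^4_{x,v}\subset L^\infty_xH^2_v$, the bracket multiplied by $w$ has norm at most $C\varepsilon\n u_{L^2}$ in $L^2(\T^3\times\R^3)$. Together with Lemma \ref{lem:splitting}(ii) and Plancherel's formula, this gives $\sum_{\mathbf k}\n{S_{\mathbf k}}_Y^2\leq C\varepsilon^2\sum_{\mathbf k}\n{u_{\mathbf k}}_X^2$, and the left-hand side is finite for each $T$. Lemma \ref{lem:field} therefore yields
\[
\sum_{\mathbf k}\n{u_{\mathbf k}}_X^2\leq C\n{wu(0)}_{L^2}^2+C\varepsilon^2\sum_{\mathbf k}\n{u_{\mathbf k}}_X^2,
\]
where the sums are finite and $C$ does not depend on $T$. We absorb the last term and let $T\to\infty$ to obtain \eqref{eq:homogenization}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{No field}

If $\kappa_0=0$, then $D_\nu=1$, and every $\gamma<k_0\tau-C_0\nu\tau^2$ is allowed in Lemma \ref{lem:field}. Optimizing in $\tau$, we see that \eqref{eq:homogenization} holds for the Landau equation with $\gamma=c\min(k_0,k_0^2/\nu)$, where $c>0$ is an absolute constant.

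\subsection{Langmuir waves}

Let $\kappa_0=1$. For $|\lambda-i|\leq\frac1{10}$, we can rotate the contour in \eqref{eq:D0} to $e^{-i\pi/6}\R_+$, on which $\re t^2\geq0$ and $\re(\lambda t)\geq\frac25|t|$. This gives $D_0(\lambda)=1+\lambda^{-2}+O(k^2)$. For small $k$ there is thus a simple root $i+O(k^2)$, and its conjugate is also a root. Both lie in $\{\re\lambda>-\frac35k\}$. By Theorem \ref{thm:limit}, the Langmuir waves of Landau's theory are then limits of true eigenmodes of the plasma with Coulomb collisions. On a large torus, the restriction $\gamma<\tau_*k_0$ in Theorem \ref{thm:nonlinear} is consequently automatic, and every rate below the collisionless Landau rate is allowed for small $\nu$.

The strip also covers the values of $k$ commonly used in simulations. For instance, at $k=\frac12$ the least damped roots are numerically $-0.153\pm1.416i$, see \cite{Can}, while the strip contains $\{\re\lambda>-0.3\}$.

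\begin{thebibliography}{99}
\bibitem{AC} J. Aguilar and J.-M. Combes, A class of analytic perturbations for one-body Schr\"odinger Hamiltonians, \emph{Comm. Math. Phys.} 22 (1971).
\bibitem{BZZ} J. Bedrossian, W. Zhao and R. Zi, Landau damping and the long-time collisionless limit of the Vlasov--Poisson--Landau equation, arXiv:2508.17420.
\bibitem{Caf} R. Caflisch, The Boltzmann equation with a soft potential I, \emph{Comm. Math. Phys.} 74 (1980).
\bibitem{Can} J. Canosa, Numerical solution of Landau's dispersion equation, \emph{J. Comput. Phys.} 13 (1973).
\bibitem{CM} K. Carrapatoso and S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, \emph{Ann. PDE} 3 (2017).
\bibitem{CLN} S. Chaturvedi, J. Luk and T. Nguyen, The Vlasov--Poisson--Landau system in the weakly collisional regime, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{CH} J. D. Crawford and P. Hislop, Application of the method of spectral deformation to the Vlasov--Poisson system, \emph{Ann. Physics} 189 (1989).
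\bibitem{Deg} P. Degond, Spectral theory of the linearized Vlasov--Poisson equation, \emph{Trans. Amer. Math. Soc.} 294 (1986).
\bibitem{DL} P. Degond and M. Lemou, Dispersion relations for the linearized Fokker--Planck equation, \emph{Arch. Ration. Mech. Anal.} 138 (1997).
\bibitem{FT} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989).
\bibitem{GZ} J. Galkowski and M. Zworski, Viscosity limits for zeroth-order pseudodifferential operators, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{Guo02} Y. Guo, The Landau equation in a periodic box, \emph{Comm. Math. Phys.} 231 (2002).
\bibitem{Guo12} Y. Guo, The Vlasov--Poisson--Landau system in a periodic box, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{JW} M. J\'ez\'equel and J. Wang, Orr--Sommerfeld equation and complex deformation, arXiv:2503.22274.
\bibitem{Jor} R. Jorge, P. Ricci, S. Brunner et al., Linear theory of electron-plasma waves at arbitrary collisionality, \emph{J. Plasma Phys.} 85 (2019).
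\bibitem{Lan} L. Landau, On the vibrations of the electronic plasma, \emph{J. Phys. USSR} 10 (1946).
\bibitem{LB} A. Lenard and I. Bernstein, Plasma oscillations with diffusion in velocity space, \emph{Phys. Rev.} 112 (1958).
\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications I}, Springer, 1972.
\bibitem{NBS} C. S. Ng, A. Bhattacharjee and F. Skiff, Kinetic eigenmodes and discrete spectrum of plasma oscillations in a weakly collisional plasma, \emph{Phys. Rev. Lett.} 83 (1999).
\bibitem{SS} R. Short and A. Simon, Damping of perturbations in weakly collisional plasmas, \emph{Phys. Plasmas} 9 (2002).
\bibitem{SG} R. Strain and Y. Guo, Exponential decay for soft potentials near Maxwellian, \emph{Arch. Ration. Mech. Anal.} 187 (2008).
\bibitem{SO} C. H. Su and C. Oberman, Collisional damping of a plasma echo, \emph{Phys. Rev. Lett.} 20 (1968).
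\bibitem{Tri} I. Tristani, Landau damping for the linearized Vlasov Poisson equation in a weakly collisional regime, arXiv:1603.07219.
\bibitem{Zwo} M. Zworski, Scattering resonances as viscosity limits, in \emph{Algebraic and analytic microlocal analysis}, Springer, 2018.
\end{thebibliography}

\end{document}
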